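\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}

\newtheorem{theorem}{Theorem}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\wh}{\widehat}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Acc}{\mathrm{Acc}}
\newcommand{\Rej}{\mathrm{Rej}}

\title[Undecidability of the multilinear multiplier problem]{Undecidability of the multilinear Fourier multiplier problem on Hardy spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
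\subjclass[2020]{Primary 42B15, 42B30, 03D35; Secondary 11B30}
\keywords{Fourier multipliers, Multilinear operators, Hardy spaces, Undecidability}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether a rational function is an $m$-linear Fourier multiplier from $H^{p_1}\times\dots\times H^{p_m}$ to $H^p$, or to $L^p$. The exponents, the dimension and a bound for the degree can all be fixed in advance. The result covers $H^1\times\dots\times H^1\to H^{1/m}$ and $L^2\times\dots\times L^2\to L^{2/m}$ for every $m\ge5$, and every rational $p<1$ once $m$ is large. We also prove undecidability in the Banach range, for symbols built from complex Gaussians.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To a function $\sigma$ on $(\R^n)^m$ one associates the $m$-linear operator
$$
T_\sigma(f_1,\dots,f_m)(x):=\int_{(\R^n)^m}\sigma(\vec\xi\,)\prod_{j=1}^m\wh{f_j}(\xi_j)\,e^{2\pi i\langle x,\xi_1+\dots+\xi_m\rangle}\,d\vec\xi .
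$$
The multiplier problem asks for which $\sigma$ this operator is bounded. For $m=1$ and the space $L^2$, Plancherel's theorem gives the complete answer $\sigma\in L^\infty$. If $\sigma$ is a rational function with integer coefficients, Tarski's algorithm can check this condition. On other Lebesgue spaces one has the sufficient conditions of Mihlin \cite{Mi} and H\"ormander \cite{Ho}.

For $p\le1$ the natural spaces are the Hardy spaces. Fix a Schwartz function $\theta$ with $\wh\theta=1$ on $\{|\xi|\le1\}$ and $\wh\theta=0$ outside $\{|\xi|\le2\}$, put $\theta_R:=R^n\theta(R\,\cdot)$, and set
$$
\|f\|_{H^p}:=\Big\|\sup_{R>0}|\theta_R*f|\Big\|_{L^p}.
$$
Then $H^p=L^p$ for $p>1$. The class $\mathscr S_0$ of Schwartz functions with all moments zero is dense in $H^p$ for $p<\infty$. Let $\mathcal L_s^2[\sigma]$ denote the supremum over $R>0$ of the Sobolev norm of $\sigma(R\,\cdot)\Psi$ in $L^2_s$, where $\Psi$ is a smooth cutoff to the unit annulus.

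\begin{known}[\cite{CT}]
Let $m=1$, $0<p\le1$ and $s>n/p-n/2$. If $\mathcal L^2_s[\sigma]<\infty$, then $T_\sigma$ is bounded on $H^p$.
\end{known}

For $m\ge2$ the estimate in question is
\begin{equation}\label{main}
\|T_\sigma(f_1,\dots,f_m)\|_{H^p(\R^n)}\lesssim\prod_{j=1}^m\|f_j\|_{H^{p_j}(\R^n)},\qquad f_j\in\mathscr S_0,\qquad \frac1p=\sum_{j=1}^m\frac1{p_j}.
\end{equation}
When $p\le1$ it forces
\begin{equation}\label{moment}
\int_{\R^n}x^\alpha\,T_\sigma(f_1,\dots,f_m)(x)\,dx=0\qquad\text{for }|\alpha|\le n/p-n.
\end{equation}
The multilinear theory began with Coifman and Meyer \cite{CM}, and Sobolev conditions were introduced into it by Tomita \cite{To}. Grafakos, Nakamura, Nguyen and Sawano \cite{GNNS} showed that \eqref{moment} implies \eqref{main} for symbols of Coifman--Meyer type. The next theorem has the optimal smoothness. Its first part is from \cite{LHH}, and its second part is due to Lee and Park \cite{LP}; see also \cite{LP2}.

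\begin{known}[\cite{LHH,LP}]
Let $0<p_1,\dots,p_m<\infty$. Suppose that $\mathcal L_s^2[\sigma]<\infty$, where $s>mn/2$ and
$$
\frac1p-\frac12<\frac sn+\sum_{j\in J}\Big(\frac1{p_j}-\frac12\Big)\qquad\text{for all }J\subset\{1,\dots,m\}.
$$
Then \eqref{main} holds with $L^p$ in place of $H^p$. If moreover $m=3$, $p\le1$ and \eqref{moment} is satisfied, then \eqref{main} holds.
\end{known}

Such theorems are sharp for classes of symbols, but they leave open which individual symbols are multipliers. A result of Christ, related to the sum-difference inequalities of Katz and Tao \cite{KT}, shows that arithmetic can play a role.

\begin{known}[\cite{Ch}]
Let $\lambda\in\R\setminus\{0,\pm1\}$. The operator $\int_{-1}^1f_1(x+t)f_2(x-t)f_3(x+\lambda t)\,dt$ maps $L^q\times L^q\times L^q$ to $L^{q/3}$ for some $q<3/2$ if and only if $\lambda$ is rational.
\end{known}

One might still hope for an effective necessary and sufficient condition, at least for $L^2$ inputs and very simple symbols. The purpose of this paper is to show that there is none.

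\begin{theorem}\label{thm1}
Let $m\ge5$ and $0<p_1,\dots,p_m<\infty$, and assume that $1/p=\sum_j1/p_j$ is rational. Suppose that there is an integer $l$ with
\begin{equation}\label{range}
2\le l\le m-3,\qquad p<1-\frac1l,\qquad p_j>lp\quad(1\le j\le m).
\end{equation}
Then for every sufficiently large $n$ there is a computable sequence $(\sigma_k)_{k\in\N}$ of rational functions on $(\R^n)^m$, of bounded degree and with integer coefficients, with the following properties.
\begin{enumerate}
\item Each $\sigma_k$ is smooth, is bounded together with all its derivatives, and satisfies \eqref{moment}.
\item No algorithm decides, given $k$, whether $\sigma_k$ satisfies \eqref{main}. The same is true with $L^p$ in place of $H^p$.
\end{enumerate}
\end{theorem}

For equal exponents $p_j=mp$, the hypothesis \eqref{range} amounts to $p<(m-4)/(m-3)$. Thus the theorem applies to
$$
H^1\times\dots\times H^1\to H^{1/m}\qquad\text{and}\qquad L^2\times\dots\times L^2\to L^{2/m}
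$$
for all $m\ge5$, and to any rational $p<1$ for large $m$. The phenomenon is not confined to $p<1$.

\begin{theorem}\label{thm2}
Let $2<p_1,\dots,p_9<\infty$ and $1<p<2$, with $1/p=\sum_j1/p_j$. There are an even integer $n$ and a computable sequence of quadratic forms $Q_k$ on $(\R^n)^9$, with coefficients in $\Q(i)$ and $\operatorname{Re}Q_k\ge0$, such that no algorithm decides, given $k$, whether
\begin{equation}\label{gauss}
e^{-\pi Q_k(\vec\xi\,)}\,(1+|\vec\xi\,|^2)^{-n/2}\log(2+|\vec\xi\,|^2)
\end{equation}
is a multiplier from $L^{p_1}\times\dots\times L^{p_9}$ to $L^p$.
\end{theorem}

The proof of Theorem \ref{thm1} has three steps. First, a computation is encoded by two integer matrices $M,M'$. If it accepts, then $M$ and $M'$ have a common invariant graph over a finite dimensional vector space. If it rejects, they have none over any nonzero vector space. Second, we use $M,M'$ as slopes in a multilinear average. A finite dimensional invariant graph makes this average lose exactly $\gamma$ derivatives, for an explicit $\gamma$. Conversely, from functions that lose $\gamma-o(1)$ derivatives we construct an invariant graph, possibly of infinite dimension. This converse, Lemma \ref{rigid}, is the key point. Third, we smooth by $\gamma$ derivatives and insert a rational factor that costs a logarithm, so that the two cases fall on opposite sides of boundedness.

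Undecidability is known for several other kinds of inequalities: for graph densities \cite{HN}, for conditional information inequalities \cite{KY,Li}, and recently for unconditional ones \cite{UI}. By contrast, finiteness of Brascamp--Lieb constants is decidable \cite{GGOW}. We do not use these results, but we borrow several ideas. Representing counters by commuting letters goes back to Gurevich \cite{Gu}, and versions for groups are due to Kharlampovich \cite{Kh} and Slobodskoi \cite{Sl}. Translating equations into conditions on subspaces is von Staudt's idea, which also underlies \cite{KY}. The reduction to two matrices is standard in representation theory. The passage from $\Z^N$ to $\Z$ is familiar from work on sum-difference inequalities, and discarding sets of size $L^{o(1)}$ is in the spirit of Hrushovski's coarse dimension \cite{Hr}.

\subsection*{Notation}
We write $\N=\{0,1,\dots\}$, and $\EE_R$ for the Schwartz functions whose Fourier transform is supported in $\{|\xi|\le R\}$. Implicit constants may depend on the exponents, the dimension and $k$, but never on the large parameters $R$ and $L$. The projection of a $2a$-tuple onto its first $a$ entries is denoted by $\Pi$.

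\section{Preliminaries}

\subsection{Band-limited functions}
Let $R\ge2$ and $0<q<\infty$. The Plancherel--P\'olya inequality \cite[Chapter 1]{Tr} states that
\begin{equation}\label{PP}
\Big(\sum_{y\in\Z^n}\sup_{|Rx-y|\le C}|f(x)|^q\Big)^{1/q}\lesssim_C R^{n/q}\|f\|_{L^q},\qquad f\in\EE_R .
\end{equation}
Also $f=\sum_{y\in\Z^n} f(y/4R)\,\vartheta(4R\,\cdot-y)$ for a fixed $\vartheta\in\EE_1$. Hence, if $S$ is a linear multiplier operator, $p\le1$, and $X$ is $L^p$ or $H^p$, then
\begin{equation}\label{sample}
\|Sf\|_X\lesssim R^{n/p}\,\|S[\vartheta(4R\,\cdot)]\|_X\,\|f\|_{L^p},\qquad f\in\EE_R .
\end{equation}
In particular
\begin{equation}\label{deriv}
\|\partial^\alpha f\|_{H^p}\lesssim R^{|\alpha|}\|f\|_{L^p}\qquad\text{if }f\in\EE_R,\quad|\alpha|>n/p-n,
\end{equation}
because $\partial^\alpha\vartheta\in H^p$ for such $\alpha$. We also recall that $\|f\|_{H^q}\sim\|f\|_{L^q}$ when $\wh f$ is supported in an annulus $|\xi|\sim R$.

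Call $\chi$ a \emph{bump at scale $R$} if it is supported in $\{|\vec\xi\,|\le CR\}$ and $|\partial^\alpha\chi|\lesssim_\alpha R^{-|\alpha|}$. Expanding $\chi$ in a Fourier series gives
\begin{equation}\label{series}
T_{\sigma\chi}(f_1,\dots,f_m)=\sum_{\lambda\in\Z^{mn}}c_\lambda\,T_\sigma(f_1^\lambda,\dots,f_m^\lambda).
\end{equation}
Here $f_j^\lambda$ is a translate of $\theta_{CR}*f_j$, and $c_\lambda$ decays rapidly, uniformly in $R$.

The next lemma supplies the logarithm mentioned in the introduction.

\begin{lemma}\label{loglemma}
Let $0<p<1$ and $n\ge3$, and suppose that $\kappa:=n/p-n$ is an integer. Put $\mu(\xi):=\xi_1^{\kappa+2}/(1+|\xi|^2)$, where $\xi_1$ is the first coordinate of $\xi\in\R^n$.
\begin{enumerate}
\item For $f\in\EE_R$ we have $\|\mu(D)f\|_{L^p}\lesssim R^\kappa(\log R)^{1/p}\|f\|_{L^p}$.
\item If $\phi$ is a Schwartz function with $\int\phi\ne0$, then $R^{n/p-\kappa}\|\mu(D)[\phi(R\,\cdot)]\|_{L^p}\to\infty$ as $R\to\infty$.
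\end{enumerate}
\end{lemma}

\begin{proof}
The function $\mu$ is a symbol of order $\kappa$. So the inverse Fourier transform of $\mu\,\wh\vartheta(\cdot/4R)$ is dominated by $\sum_{1\le2^i\lesssim R}2^{i(n+\kappa)}(1+2^i|x|)^{-N}$. Since $(n+\kappa)p=n$, its $L^p$ norm is $O((\log R)^{1/p})$. Now (1) follows from \eqref{sample}.

The quantity in (2) equals $\|\mu_R(D)\phi\|_{L^p}$, where $\mu_R:=\xi_1^{\kappa+2}/(R^{-2}+|\xi|^2)$. As $R\to\infty$, the function $\mu_R(D)\phi$ converges pointwise to a nonzero multiple of $\partial_1^{\kappa+2}(|\cdot|^{2-n}*\phi)$. For large $|x|$ the latter equals
$$
\Big(\int\phi\Big)\,\partial_1^{\kappa+2}|x|^{2-n}+O(|x|^{-n/p-1}).
$$
The main term is homogeneous of degree $-n/p$ and does not vanish on the first axis. So the limit is not in $L^p$, and Fatou's lemma gives (2).
\end{proof}

\subsection{Sumset inequalities}
We use three standard facts; see \cite[Chapters 2 and 6]{TV}. The sets are finite and nonempty, and in the first two facts they lie in an abelian group.
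\begin{itemize}
\item[(S1)] (Ruzsa covering) If $|S+A|\le K|A|$, then $S\subset A-A+E$ for some $E\subset S$ with $|E|\le K$.
\item[(S2)] (Pl\"unnecke--Ruzsa) If $|A+B|\le K|B|$, then $|A+A+A-A-A|\le K^5|B|$.
\item[(S3)] (Balog--Szemer\'edi--Gowers) Let $\Gamma\subset E\times E'$ be a bipartite graph with $|\Gamma|\ge|E||E'|/K$. There are $A\subset E$ and $B\subset E'$, of relative size at least $(2K)^{-C}$, such that every $y\in A$ is joined to every $y'\in B$ by at least $(2K)^{-C}|E||E'|$ walks of length three. Here $C$ is an absolute constant.
\end{itemize}

\subsection{Counter programs}\label{programs}
A two-counter program has two counters with values in $\N$, and finitely many states. Among these are an initial state $q_0$ and two terminal states $q_{\rm acc},q_{\rm rej}$. Each nonterminal state $q$ carries one instruction, of one of the following forms:
\begin{itemize}
\item[(I)] add $1$ to counter $\iota$ and go to $q'$;
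\item[(II)] if counter $\iota$ is positive, subtract $1$ from it and go to $q'$; otherwise go to $q''$.
\end{itemize}
Let $\Acc$ and $\Rej$ be the sets of $k\in\N$ for which the run from state $q_0$ with counters $(k,0)$ ends in $q_{\rm acc}$ and in $q_{\rm rej}$, respectively. By Minsky's theorem \cite{Min} such programs simulate all Turing machines. Since there exist recursively inseparable pairs of recursively enumerable sets, we can fix a program for which
\begin{equation}\label{insep}
\text{no recursive set contains $\Rej$ and is disjoint from $\Acc$.}
\end{equation}

\section{Proof of Theorem \ref{thm1}: Reduction to a lattice inequality}\label{reduction}

A rational $2a\times2a$ matrix acts on $\VV^{2a}$ for every $\Q$-vector space $\VV$. A \emph{model} for a pair $(M,M')$ of such matrices consists of a nonzero $\Q$-vector space $\VV$ and a subspace $\UU\subset\VV^{2a}$ such that
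$$
M\UU\subset\UU,\qquad M'\UU\subset\UU,\qquad \Pi:\UU\to\VV^a\ \text{ is bijective}.
$$
The model is \emph{finite} if $\dim\VV<\infty$.

\begin{proposition}\label{encode}
Let $a_0$ be a positive integer. There are a multiple $a$ of $a_0$ and integer $2a\times2a$ matrices $M$ and $M'=M'(k)$, computable from $k$, with the following properties.
\begin{enumerate}
\item If $k\in\Acc$, then $(M,M')$ has a finite model.
\item If $k\in\Rej$, then $(M,M')$ has no model.
\item $M=\operatorname{diag}(M_0,M_0)$, where $\Q^a$ is divided into at least two coordinate blocks of equal size on which $M_0$ acts by distinct scalars.
\end{enumerate}
\end{proposition}

We choose $a_0$ so that
$$
\gamma:=a\Big(\frac{l-1}p-l\Big)
$$
is an even integer. It is positive by \eqref{range}. For a large integer $\tau$ put
\begin{equation}\label{Ni}
N_2:=2I+M/\tau,\qquad N_3:=3I+M'/\tau,\qquad N_i:=iI\quad(i\ne2,3).
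\end{equation}
Let $W:=\Q^{2a}$. In $W^l$, let $V_1,\dots,V_l$ be the coordinate copies of $W$, and let
$$
V_{l+i}:=\{(v,N_iv,i^2v,\dots,i^{l-1}v):v\in W\},\qquad1\le i\le m-l.
$$
All minors of the matrix $(i^r)_{i\ge1,\,r\ge0}$ are nonzero. Letting $\tau\to\infty$, we can therefore find $\tau$ such that the $N_i$ are invertible and
\begin{equation}\label{direct}
W^l\text{ is the direct sum of any $l$ of the spaces }V_1,\dots,V_m.
\end{equation}

Put $b:=(l-2)a$, $n_1:=2(l-1)a$ and $d:=la$. For $X=(X_1,\dots,X_l)\in W^l$ write $\Pi X:=(\Pi X_1,\dots,\Pi X_l)$. On $W^l\oplus\Q^b$ consider the linear maps
$$
\Lambda_0(X,\upsilon):=(\Pi X,\upsilon),\qquad\Lambda_j(X,\upsilon):=X\bmod V_j\quad(1\le j\le m).
$$
Each has rank $n_1$ and a kernel of dimension $d$. Choose a common complement $\Delta$ of these kernels. Choose bases of $\Delta$ and $\ker\Lambda_0$, and write the points of $W^l\oplus\Q^b=\Delta\oplus\ker\Lambda_0$ as $(x,t)\in\Q^{n_1}\times\Q^d$. The projection onto $\Delta$ along $\ker\Lambda_j$ has the form $x+A_jt$. After rescaling the second basis, the matrices $A_j$ have integer entries. Thus
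\begin{equation}\label{dictionary}
x\text{ and }(\Pi X,\upsilon)\text{ determine each other, and so do }x+A_jt\text{ and }X\bmod V_j.
\end{equation}
All these choices can be made by a finite search, so the $A_j$ are computable from $k$.

Let $\CC(L)$ be the best constant in the inequality
\begin{equation}\label{lattice}
\Big\|\sum_{t\in\Z^d,\,|t|\le L}\ \prod_{j=1}^mF_j(\cdot+A_jt)\Big\|_{\ell^p(\Z^{n_1})}\le\CC(L)\prod_{j=1}^m\|F_j\|_{\ell^{p_j}(\Z^{n_1})},\qquad F_j\ge0.
\end{equation}

\begin{proposition}\label{dichotomy}
\leavevmode
\begin{enumerate}
\item If $(M,M')$ has a finite model, then $\CC(L)\gtrsim L^{\gamma+d}$. This lower bound is attained on indicator functions of finite sets.
\item If $(M,M')$ has no model, then $\CC(L)\lesssim L^{\gamma+d-\epsilon}$ for some $\epsilon>0$.
\end{enumerate}
\end{proposition}

The two propositions are proved in Sections \ref{pfencode} and \ref{pfdichotomy}. Here we deduce Theorem \ref{thm1} from them.

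\subsection{The symbol}
Choose $n_2\ge3$ so that $\kappa:=n_2/p-n_2$ is an even integer, and let $\mu$ be the function of Lemma \ref{loglemma} on $\R^{n_2}$. Let $n=n_1+n_2+n_3$, where $n_3\ge1$ is arbitrary. Write points of $\R^n$ as $(x,x',x'')$ and frequencies as $\zeta=(\xi,\xi',\xi'')$. Fix an even integer $J>n/p-n$ and put $K:=(\gamma+\kappa+J)/2$. Define
$$
\widetilde\sigma_k(\vec\zeta\,):=\frac{\big(\sum_j\xi_j''\big)_1^J\ \mu\big(\sum_j\xi_j'\big)}{\prod_{i=1}^d\big(1+\big(\sum_jA_j^T\xi_j\big)_i^2\big)},\qquad
\sigma_k:=\frac{\widetilde\sigma_k}{(1+|\vec\zeta\,|^2)^K},
$$
where the outer subscripts denote coordinates. Then $T_{\widetilde\sigma_k}=c\,\partial_{x_1''}^J\,\mu(D_{x'})\,\mathcal A$ with $c\ne0$, where
$$
\mathcal A(g_1,\dots,g_m)(x):=\int_{\R^d}e^{-2\pi(|t_1|+\dots+|t_d|)}\prod_{j=1}^mg_j(x+A_jt)\,dt
$$
acts in the variable $x$ only. The symbol $\sigma_k$ is bounded with all its derivatives. It satisfies \eqref{moment}, since $T_{\sigma_k}(\vec f\,)$ is a $J$th derivative of a Schwartz function.

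We will show that \eqref{main} holds for $k\in\Rej$, and that it fails for $k\in\Acc$, even with $L^p$ in place of $H^p$. Since $\|g\|_{L^p}\le\|g\|_{H^p}$ for Schwartz functions, Theorem \ref{thm1} then follows from \eqref{insep}.

\subsection{Boundedness when $k\in\Rej$}
Let $g_j\in\EE_R(\R^{n_1})$ and $F_j(y):=\sup_{|Rx-y|\le C}|g_j(x)|$, with $C$ large. If $y\in\Z^{n_1}$ is a nearest lattice point to $Rx$, then
$$
|\mathcal A(\vec g\,)(x)|\lesssim R^{-d}\sum_{t\in\Z^d}e^{-|t|/R}\prod_jF_j(y+A_jt).
$$
Apply Proposition \ref{dichotomy}(2) with $L=2^iR$, sum over $i\ge0$, and use \eqref{PP}. This gives
$$
\|\mathcal A(\vec g\,)\|_{L^p}\lesssim R^{\gamma-\epsilon}\prod_j\|g_j\|_{L^{p_j}}.
$$
By H\"older's inequality in $(x',x'')$, the same bound holds for $g_j\in\EE_R(\R^n)$. Since $\mathcal A(\vec g\,)\in\EE_{mR}$, Lemma \ref{loglemma}(1) and \eqref{deriv} yield
$$
\|T_{\widetilde\sigma_k}(\vec g\,)\|_{H^p}\lesssim R^{2K-\epsilon}(\log R)^{1/p}\prod_j\|g_j\|_{L^{p_j}}.
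$$
Now write $(1+|\vec\zeta\,|^2)^{-K}=\sum_{R=2,4,8,\dots}R^{-2K}\chi_R$, where $\chi_R$ is a bump at scale $R$. By \eqref{series} and the bound $\|\theta_{CR}*f_j\|_{L^{p_j}}\le\|f_j\|_{H^{p_j}}$,
$$
\|T_{\sigma_k}(\vec f\,)\|_{H^p}^p\lesssim\sum_RR^{-\epsilon p}\log R\ \prod_j\|f_j\|_{H^{p_j}}^p.
$$
The series converges, which proves \eqref{main}.

\subsection{Unboundedness when $k\in\Acc$}
Let $E_j$ be the sets given by Proposition \ref{dichotomy}(1) for $L=R$. Take a nonnegative $\varphi\in\EE_1(\R^{n_1})$ with $\varphi\ge1$ on a large ball, and put $g_j(x):=\sum_{y\in E_j}\varphi(Rx-y)$. Then $\|g_j\|_{L^{p_j}}\lesssim(R^{-n_1}|E_j|)^{1/p_j}$. Moreover
$$
\mathcal A(\vec g\,)(x)\gtrsim R^{-d}\sum_{|t|\le R}\prod_j\mathbf 1_{E_j}(y+A_jt)
$$
when $y$ is a nearest lattice point to $Rx$. Hence $\|\mathcal A(\vec g\,)\|_{L^p}\gtrsim R^\gamma\prod_j\|g_j\|_{L^{p_j}}$.

Fix a nonzero $\phi\ge0$ in $\EE_1(\R^{n_2})$, and a nonzero Schwartz function $\psi$ with $\wh\psi$ supported in $[1,2]^{n_3}$. Put
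$$
f_j(x,x',x''):=g_j(x)\,\phi(Rx')\,\psi(Rx'').
$$
The spectrum of $f_j$ lies in $|\zeta|\sim R$, so $f_j\in\mathscr S_0$ and $\|f_j\|_{H^{p_j}}\sim\|f_j\|_{L^{p_j}}$. The function $T_{\widetilde\sigma_k}(\vec f\,)$ is a tensor product. Applying Lemma \ref{loglemma}(2) to $\phi^m$, we find that
\begin{equation}\label{blowup}
R^{-2K}\,\|T_{\widetilde\sigma_k}(\vec f\,)\|_{L^p}\Big/\prod_j\|f_j\|_{H^{p_j}}\longrightarrow\infty\qquad(R\to\infty).
\end{equation}
On the product of the spectra, $R^{-2K}\widetilde\sigma_k$ agrees with $\sigma_k\chi$ for a bump $\chi$ at scale $R$. If $T_{\sigma_k}$ were bounded into $L^p$, then \eqref{series} would bound the left side of \eqref{blowup}. This completes the proof of Theorem \ref{thm1}. \qed

\begin{remark}
Take $m=5$ and $p_j=2$. If ZFC is consistent, then for some $k$ the estimate $L^2\times\dots\times L^2\to L^{2/5}$ for $\sigma_k$ is neither provable nor refutable in ZFC. Indeed, ZFC proves it for each $k\in\Rej$ and refutes it for each $k\in\Acc$. If ZFC settled every case, a search through all proofs would contradict \eqref{insep}.
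\end{remark}

\section{Auxiliary lemmas}

The first lemma turns a finite model into sets of lattice points. The second goes in the opposite direction.

\begin{lemma}\label{sets}
Suppose that $(M,M')$ has a finite model. Let $\mathcal B$ be a finite subset of the unital $\Q$-algebra generated by $M$ and $M'$. For each $L\ge1$ there are sets $P\subset P^*\subset\Z^{2a}$, consisting of points of size $O(L)$, such that $|P|\gtrsim L^a$, the map $\Pi$ is injective on $P^*$, and $BP+B'P\subset P^*$ for all $B,B'\in\mathcal B$. In particular $|P^*|\lesssim L^a$.
\end{lemma}

\begin{proof}
We may take $\VV=\Q^N$, so that $\dim\UU=aN$. Let $\UU(T)$ be the set of integer points of $\UU$ whose entries are at most $T$ in absolute value. Then $|\UU(T)|\gtrsim T^{aN}$. Let $q$ be a common denominator for $\mathcal B$. For a large integer $C$, the set $\UU(CT)$ contains $q\,\UU(T)$ and all the sets $qB\,\UU(T)+qB'\UU(T)$.

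Take $T:=\lceil L^{1/N}\rceil$. The functional $\lambda(v):=\sum_{i=1}^N(3CT)^{i-1}v_i$ is injective on $\Z^N\cap[-CT,CT]^N$. Applied to each component, it gives a map $\VV^{2a}\to\Q^{2a}$ that commutes with $\Pi$ and with all rational matrices. The sets $P:=\lambda(q\,\UU(T))$ and $P^*:=\lambda(\UU(CT))$ have the required properties.
\end{proof}

In the next lemma, sets and functions depend on an integer $L$ that tends to infinity along a sequence. A set of rational vectors is \emph{moderate} if its points have size $O(L)$ and a common denominator independent of $L$. A set is \emph{small} if it has at most $L^{o(1)}$ elements.

\begin{lemma}\label{rigid}
Let $N_1,N_2,N_3$ be as in \eqref{Ni} and invertible. Let $\Gamma\subset W\times W$ be moderate. Suppose that, as $(y,y')$ ranges over $\Gamma$,
\begin{enumerate}
\item each of $y$, $y'$, $y+N_1y'$, $y+N_2y'$, $y+N_3y'$ takes at most $L^{a+o(1)}$ values;
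\item $(\Pi y,\Pi y')$ takes at least $L^{2a-o(1)}$ values.
\end{enumerate}
Then $(M,M')$ has a model.
\end{lemma}

\begin{proof}
\emph{Step 1: an approximate group.} Passing to a subset, we may assume that $(\Pi y,\Pi y')$ is injective on $\Gamma$. Let $E,E'$ be the two projections of $\Gamma$. Choose $T=L^{o(1)}$ with $T\to\infty$, $|\Gamma|\ge L^{2a}/T$ and $|E|\le TL^a$. At most $L^a/T^2$ points of $\Pi E$ have more than $T^3$ preimages in $E$. They account for $O(L^{2a}/T^2)$ elements of $\Gamma$, which we delete. Now the fibres of $\Pi$ on $E$ have size at most $T^3$. Also $|\Gamma|\ge L^{2a-o(1)}$, so $|E|$ and $|E'|$ are both $L^{a+o(1)}$.

Let $A\subset E$ and $B\subset E'$ be given by (S3). Then $|A|$, $|B|$ and $|\Pi A|$ are all $L^{a+o(1)}$. For a walk $y,y_1',y_1,y'$ in $\Gamma$ we have
$$
y+N_iy'=(y+N_iy_1')-(y_1+N_iy_1')+(y_1+N_iy').
$$
Given $y$ and $y'$, the three terms on the right determine the walk. So each element of $A+N_iB$ has at least $L^{2a-o(1)}$ representations, among at most $L^{3a+o(1)}$ triples. Therefore
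\begin{equation}\label{smallsum}
|A+N_iB|\le L^{a+o(1)},\qquad i=1,2,3.
\end{equation}
Since $N_1=I$, it follows from (S2) that $|A+A+A-A-A|\le L^{a+o(1)}$.

Call a set \emph{controlled} if it is contained in $A-A+E_0$ for some small $E_0$. By (S1), $A+A-A-A$ is controlled. Hence sums and differences of controlled sets are controlled. By \eqref{smallsum} and (S1), each $N_iB$ is controlled, and $A\subset B-B+E_0$ with $E_0$ small. It follows that $N_i$ maps controlled sets to controlled sets.

\emph{Step 2: the model.} Consider the families, indexed by $L$, of functions $\{1,\dots,L\}\to\Q$ with moderate range. They form a $\Q$-vector space. Let $\VV$ be its quotient by the subspace of families with small range. The function $j\mapsto j$ shows that $\VV\ne0$. Elements of $\VV^{2a}$ are represented by $W$-valued functions. Let $\UU$ consist of those whose range is controlled; this does not depend on the representative. By Step 1, $\UU$ is an additive subgroup that is invariant under $N_2$ and $N_3$.

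The map $\Pi:\UU\to\VV^a$ is injective. Indeed, let $S\subset A-A+E_0$, with $E_0$ and $\Pi S$ small. Each fibre $S_u$ of $\Pi$ on $S$ satisfies
$$
|\Pi A|\,|S_u|\le|A+S_u|\le|A+A-A|\,|E_0|\le L^{a+o(1)}.
$$
So the fibres are uniformly small, and $S$ is small.

The map is also surjective. Let $\phi$ be a function with moderate range $S\subset\Q^a$. The set $S+\Pi A$ is moderate, so $|S+\Pi A|\lesssim L^a\le L^{o(1)}|\Pi A|$. By (S1) we can write $\phi(j)=\Pi(y_j-y_j^*)+u_j$, with $y_j,y_j^*\in A$ and $u_j$ in a small subset of $S$. The function $j\mapsto y_j-y_j^*+(u_j,0)$ has moderate and controlled range, and it projects to $\phi$.

Thus $\UU$ is the graph of an additive map $\VV^a\to\VV^a$. Such a map is $\Q$-linear, so $\UU$ is a subspace. By \eqref{Ni} it is invariant under $M$ and $M'$.
\end{proof}

\section{Proof of Proposition \ref{encode}}\label{pfencode}

\subsection{From programs to recurrences}
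A \emph{recurrence system} has finitely many unknown functions on $\N^3$, one of which is called $c_*$. It has finitely many equations, each of the form
\begin{equation}\label{rec}
\sum_r\lambda_r\,c_r(\mathbf i+\mathbf v_r)=0\qquad\text{for all }\mathbf i\in\N^3\text{ with }i_\iota=0\text{ for }\iota\in\mathcal I.
\end{equation}
Here the $c_r$ are unknowns, $\lambda_r\in\Z$, $\mathbf v_r\in\N^3$ and $\mathcal I\subset\{1,2,3\}$. We construct a system, in which only the coefficients depend on $k$, with the following properties.
\begin{itemize}
\item[(a)] If $k\in\Acc$, it has a finitely supported rational solution with $c_*(\mathbf 0)\ne0$.
\item[(b)] If $k\in\Rej$, every solution with values in a $\Q$-vector space has $c_*(\mathbf 0)=0$.
\end{itemize}

Add a third counter, a clock, to the program of Section \ref{programs}. It starts at $0$, and after every instruction we insert a state that adds $1$ to it. For each state $q$ take an unknown $c_q$. Impose $c_{q_{\rm rej}}=0$, and for instructions of types (I) and (II), respectively,
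\begin{align*}
&c_q(\mathbf i)=c_{q'}(\mathbf i+\mathbf e_\iota);\\
&c_q(\mathbf i+\mathbf e_\iota)=c_{q'}(\mathbf i),\qquad c_q(\mathbf i)=c_{q''}(\mathbf i)\ \text{ if }i_\iota=0.
\end{align*}
These equations say that $c_q(\mathbf i)$ is constant along runs.

To bring in the input, we omit trailing zero arguments, add unknowns $c_*$ and $c_{**}$, and require
\begin{equation}\label{input}
(i-k)\big(c_*(i+1)-c_*(i)\big)=0,\qquad c_*(i)-c_{q_0}(i)=(i-k)\,c_{**}(i).
\end{equation}
These two relations have the shape $u'(i)=(i-k)u(i)$. Each can be put in the form \eqref{rec} by means of two new unknowns $g,g'$ and the equations
\begin{gather*}
g(i+1,j)=g(i,j+1),\qquad g'(i+1,j)=g'(i,j+1)+g(i,j+1),\\
g'(0,j)=-k\,g(0,j),\qquad g(i,0)=u(i),\qquad g'(i,0)=u'(i).
\end{gather*}
Indeed, the first four hold exactly when $g(i,j)=u(i+j)$ and $g'(i,j)=(i-k)u(i+j)$. These functions are finitely supported if $u$ is.

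If $k\in\Rej$, then $c_{q_0}(k)=0$. So \eqref{input} gives $c_*(0)=c_*(k)=0$, which is (b).

If $k\in\Acc$, let $\mathcal S$ be the set of configurations $(q,\mathbf i)$ whose run ends in the same configuration as the run on input $k$. The clock increases at every second step, so these runs have bounded length, and $\mathcal S$ is finite. Put $c_q(\mathbf i):=\mathbf 1_{\mathcal S}(q,\mathbf i)$, and $c_*:=\mathbf 1_{[0,k]}$ on the first axis. Since $c_*(k)=c_{q_0}(k)=1$, the second equation in \eqref{input} has a finitely supported solution $c_{**}$. Setting all unspecified values equal to zero, we obtain (a).

\subsection{From recurrences to operator equations}
Take operator unknowns $\mathsf a_\iota,\mathsf z_\iota$ for $\iota=1,2,3$, an unknown $\mathsf c$ for each unknown function $c$, and one more unknown $\mathsf u$. Require that $\mathsf a_\iota,\mathsf z_\iota$ commute with $\mathsf a_{\iota'},\mathsf z_{\iota'}$ for $\iota\ne\iota'$. Write $(\ad\mathsf x)\mathsf y:=\mathsf{xy}-\mathsf{yx}$. For each equation \eqref{rec} impose
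\begin{equation}\label{oprec}
\prod_{\iota\in\mathcal I}(\ad\mathsf z_\iota)\sum_r\lambda_r\prod_{\iota=1}^3(\ad\mathsf a_\iota)^{v_{r,\iota}}\,\mathsf c_r=0.
\end{equation}
Finally impose
\begin{equation}\label{unit}
\mathsf{wu}+\mathsf{uw}=I,\qquad\text{where }\mathsf w:=(\ad\mathsf z_1)(\ad\mathsf z_2)(\ad\mathsf z_3)\,\mathsf c_*.
\end{equation}

Let $k\in\Rej$, and suppose that these equations have a solution in linear operators on a $\Q$-vector space $\VV$. Define operator-valued functions by
$$
c(\mathbf i):=\prod_{\iota=1}^3\big[(\ad\mathsf z_\iota)(\ad\mathsf a_\iota)^{i_\iota}\big]\,\mathsf c .
$$
Factors with different $\iota$ commute. Applying the brackets with $\iota\notin\mathcal I$ to \eqref{oprec} shows that these functions satisfy \eqref{rec}. By (b), $\mathsf w=c_*(\mathbf 0)=0$. So \eqref{unit} forces $\VV=0$.

Let $k\in\Acc$, and take the solution from (a). Let $F$ be the space of rational-valued functions supported in a cube $\{0,\dots,N\}^3$ that contains the supports of this solution. On $F$ define $(a_\iota c)(\mathbf i):=c(\mathbf i+\mathbf e_\iota)$ and $z_\iota c:=\mathbf 1_{\{i_\iota=0\}}c$. Let $\VV$ be the exterior algebra of $F$, which is finite dimensional. Let $\mathsf a_\iota,\mathsf z_\iota$ be the derivations of $\VV$ that extend $a_\iota,z_\iota$, and let $\mathsf c$ be exterior multiplication by $c$.

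The commutation relations are inherited from $F$. The operator $(\ad\mathsf a_\iota)\mathsf c$ is multiplication by $a_\iota c$, and similarly for $\mathsf z_\iota$. Hence \eqref{oprec} holds, and $\mathsf w$ is multiplication by the nonzero vector $z_1z_2z_3c_*$. Let $\mathsf u$ be contraction with a functional that equals $1$ on this vector. Then \eqref{unit} holds as well.

\subsection{From operator equations to two matrices}
Introduce new unknowns for all monomials that occur, building them one letter at a time. We obtain an equivalent system in unknowns $T_1,\dots,T_r$ whose equations have the form
\begin{equation}\label{normal}
T_i\,\ell(T)=\ell'(T),\qquad T=(I,T_1,\dots,T_r).
\end{equation}
Here $\ell,\ell'$ are linear forms with integer coefficients, and $\ell=0$ is allowed. We include the trivial equations $T_iI=T_i$.

Let $W_0$ be the direct sum of $\Q^{r+1}$, of $r$ copies of $\Q^2$, and of $r-1$ copies of $\Q$. The last summands serve only to make $\dim W_0=4r$. Let $\Pi_0$ select the first coordinate of each of the $2r$ summands. List the following matrices as $B_1,\dots,B_s$:
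\begin{itemize}
\item the projections onto the summands;
\item for each equation \eqref{normal}, the map that sends $v\in\Q^{r+1}$ to $(\ell(v),\ell'(v))$ in the $i$th copy of $\Q^2$, and vanishes on the other summands.
\end{itemize}
By repeating matrices we may assume that $a_0$ divides $s+1$.

Consider a subspace $\UU_0\subset\VV^{4r}$ that is invariant under the projections and on which $\Pi_0$ is a bijection onto $\VV^{2r}$. It is the direct sum of a graph $\{(u,T_1u,\dots,T_ru)\}$, of graphs $\{(u,S_iu)\}$, and of copies of $\VV$. It is invariant under the remaining matrices if and only if $S_i\ell(T)=\ell'(T)$ for each equation. The trivial equations give $S_i=T_i$. So a subspace $\UU_0$ of this kind that is invariant under all $B_j$ exists exactly when \eqref{normal} is solvable on $\VV$.

On $W_0^{s+1}$ define
\begin{align*}
M(v_0,\dots,v_s)&:=(0,v_1,2v_2,\dots,sv_s),\\
M'(v_0,\dots,v_s)&:=(v_1+\dots+v_s,\ v_0+B_1v_1,\ \dots,\ v_0+B_sv_s).
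\end{align*}
An $M$-invariant subspace of $(\VV^{4r})^{s+1}$ has the form $\UU_0\oplus\dots\oplus\UU_s$. It is $M'$-invariant if and only if all the $\UU_j$ coincide and are invariant under $B_1,\dots,B_s$. Put $a:=2r(s+1)$, and reorder the coordinates so that $\Pi$ is the sum of $s+1$ copies of $\Pi_0$. Then $(M,M')$ has a model over a nonzero space $\VV$ exactly when the operator equations are solvable on $\VV$. This proves (1) and (2). Property (3) is clear, and $a$ does not depend on $k$. \qed

\section{Proof of Proposition \ref{dichotomy}}\label{pfdichotomy}

Note that $(\gamma+d)p=(l-1)a=a+b$. Put $\omega_j:=p/p_j$, so that $\sum_j\omega_j=1$.

\subsection{Proof of (1)}
Apply Lemma \ref{sets}, with $\mathcal B$ consisting of $I$ and the negatives of the matrices that define $V_{l+1},\dots,V_m$. Consider the set $P^l\times\{1,\dots,L\}^b$. After a fixed dilation, its points $(x,t)$ are integral and of size $O(L)$.

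For $X\in P^l$, the class $X\bmod V_{l+i}$ is determined by the $l-1$ points
$$
X_2-N_iX_1,\quad X_3-i^2X_1,\quad\dots,\quad X_l-i^{l-1}X_1
$$
of $P^*$. For $j\le l$, the class $X\bmod V_j$ is determined by $l-1$ points of $P$. By \eqref{dictionary}, each $x+A_jt$ thus ranges over a set $E_j$ with $|E_j|\lesssim L^{(l-1)a}$. On the other hand, $x$ takes $\gtrsim L^{la+b}$ values, because $\Pi$ is injective on $P$. Testing \eqref{lattice} on the functions $\mathbf 1_{E_j}$ gives $\CC(CL)^p\gtrsim L^{a+b}$.

\subsection{Proof of (2)}
Suppose that $\CC(L)^p\ge L^{a+b-o(1)}$ along a sequence of integers $L\to\infty$. We will verify the hypotheses of Lemma \ref{rigid}.

\emph{Reduction to sets.} Divide $\Z^{n_1}$ into cubes of side $L$. On each cube, the sum in \eqref{lattice} involves only the values of $F_j$ on a fixed dilate of that cube. By H\"older's inequality and translation invariance, we may therefore restrict $x$ and the supports of the $F_j$ to a ball of radius $O(L)$ about the origin.

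Normalize $\|F_j\|_{\ell^{p_j}}=1$. Values below $L^{-C}$ contribute $O(1)$ if $C$ is large, and the other values fall into $O(\log L)$ dyadic ranges. So there are nonempty sets $E_j$ with
$$
\sum_{|x|\lesssim L}\big|\{t:|t|\le L,\ x+A_jt\in E_j\text{ for all }j\}\big|^p\ge L^{a+b-o(1)}\prod_j|E_j|^{\omega_j}.
$$
Let $\GG\subset W^l$ be the set of components $X$ of the points $(x,t)$ counted here. It is moderate, and $\upsilon$ takes $O(L^b)$ values. By \eqref{dictionary},
$$
\sum_u|\GG\cap\Pi^{-1}u|^p\ge L^{a-o(1)}\prod_j|\GG\bmod V_j|^{\omega_j}.
$$
Keeping only the fibres of $\Pi$ whose size lies in a suitable dyadic range, we get
\begin{equation}\label{setineq}
|\Pi\GG|^{1-p}\,|\GG|^p\ge L^{a-o(1)}\prod_j|\GG\bmod V_j|^{\omega_j}.
\end{equation}
Since the fibres now have comparable sizes, \eqref{setineq} persists for every subset of relative size $L^{-o(1)}$.

\emph{Passage to entropy.} Let $\Phi$ range over the six maps $\Pi X$, $X_1$, $X_2$ and $X_2-N_iX_1$, $i=1,2,3$. Sort the points of $\GG$ by the dyadic sizes $\mu_\Phi$ of their six fibres, and let $\GG'$ be the largest class. Then $|\GG'|\ge L^{-o(1)}|\GG|$. The fibres of $\Phi$ on $\GG'$ have size at most $2\mu_\Phi$, and $|\Phi(\GG')|\le|\GG|/\mu_\Phi$.

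Let $X$ be uniformly distributed on $\GG'$, and let $h$ denote Shannon entropy to the base $L$. The preceding bounds give
\begin{equation}\label{regular}
h(\Phi(X))=\log_L|\Phi(\GG')|+o(1).
\end{equation}
So \eqref{setineq} implies
\begin{equation}\label{entropy}
(1-p)h(\Pi X)+p\,h(X)-\sum_j\omega_j\,h(X\bmod V_j)\ge a-o(1).
\end{equation}

\emph{The case of near equality.} For a subspace $V\subset W^l$ put $e(V):=h(X)-h(X\bmod V)$. If $V\cap V'=0$, then $X\bmod V$ and $X\bmod V'$ together determine $X$, and each of them determines $X\bmod(V+V')$. Submodularity of entropy gives
\begin{equation}\label{super}
e(V)+e(V')\le e(V+V').
\end{equation}
By \eqref{direct}, it follows that $\delta_S:=h(X)-\sum_{j\in S}e(V_j)\ge0$ for every $S\subset\{1,\dots,m\}$ with $|S|=l$.

By \eqref{range}, the numbers $l\omega_j$ lie in $(0,1)$, and their sum is $l$. So $(l\omega_j)_j$ lies in the relative interior of the convex hull of the vectors $\mathbf 1_S$. Hence it equals $\sum_S\alpha_S\mathbf 1_S$, where all $\alpha_S$ are positive and $\sum_S\alpha_S=1$. Multiplying \eqref{entropy} by $l$ and rearranging, we obtain
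$$
\big(la-h(\Pi X)\big)+(l-lp-1)\big(h(X)-h(\Pi X)\big)+\sum_S\alpha_S\delta_S\le o(1).
$$
The first term is at least $-o(1)$, because $\GG'$ is moderate. The other terms are nonnegative, and $l-lp-1>0$ by \eqref{range}. Therefore $h(X)$ and $h(\Pi X)$ are both $la+o(1)$, and every $\delta_S$ is $o(1)$. Since $m>l$, this forces $e(V_j)=a+o(1)$ for every $j$.

Each of the maps $X_1$, $X_2$ and $X_2-N_iX_1$ vanishes on $l-1$ of the spaces $V_j$. By \eqref{super}, its entropy is at most $la-(l-1)a+o(1)$. By \eqref{regular}, it takes at most $L^{a+o(1)}$ values on $\GG'$. Moreover
$$
h(\Pi X_1,\Pi X_2)\ge h(\Pi X)-(l-2)a-o(1)=2a-o(1).
$$
Lemma \ref{rigid} now applies to $\Gamma:=\{(X_2,-X_1):X\in\GG'\}$, and produces a model. This proves (2). \qed

\section{Proof of Theorem \ref{thm2}}

Take $M,M'$ from Proposition \ref{encode} with $a$ even, and put $n:=a$. Let $p_{10}:=p'$, and $1/r_j:=1/p_j+1/p_{j+5}$ for $1\le j\le5$. Then all ten exponents $p_j$ lie in $(2,\infty)$, and $\sum_{j=1}^51/r_j=1$. We now regard $W$ as a phase space.

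\subsection{The symbol}
Let $N_i$ be as in \eqref{Ni}, and put $B_i:=(I+N_i)^{-1}N_i$. On $W\times W$ consider the five maps
$$
w_1:=y,\qquad w_2:=y',\qquad w_{2+i}:=(I+N_i)^{-1}(y+N_iy')=y+B_i(y'-y)\quad(i=1,2,3).
$$
We take $\tau$ so large that $N_i$ and $I+N_i$ are invertible and any two of the $w_j$ determine $(y,y')$.

Let $S$ be the cyclic shift of the blocks of $\Q^a$ in Proposition \ref{encode}(3). For $v=(v',v'')\in W$, call $\Pi v=v'$ the position and $\Theta v:=v''-Sv'$ the frequency of $v$. We have $B_2=\operatorname{diag}(B,B)$, where $B$ acts on the blocks by distinct scalars. So $BS-SB$ is invertible, and $\Theta v=\Theta B_2v=0$ implies $v=0$. Consequently all five frequencies $\Theta w_j$ vanish exactly when $y=y'$ and $\Theta y=0$.

Choose a complement of this subspace. We obtain coordinates $(x,t)\in\Q^a\times\Q^{3a}$ on $W\times W$ in which $w_j$ has position $x+A_jt$ and frequency $C_jt$. The matrices $A_j,C_j$ may be taken integral, and $t\mapsto(C_jt)_j$ is injective. Put $A_{j+5}:=A_j$ and $C_{j+5}:=-C_j$. Define
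\begin{align*}
Gf(u,\eta)&:=\int f(z)\,e^{-\pi|z-u|^2-2\pi i\langle\eta,z-u\rangle}\,dz=\int\wh f(\xi)\,e^{-\pi|\xi-\eta|^2+2\pi i\langle u,\xi\rangle}\,d\xi,\\
\Lambda(f_1,\dots,f_{10})&:=\int_{\R^a}\int_{\R^{3a}}\prod_{j=1}^{10}Gf_j(x+A_jt,C_jt)\,dt\,dx.
\end{align*}
The integral in $x$ imposes $\xi_1+\dots+\xi_{10}=0$, and the integral in $t$ is Gaussian. So $\Lambda$ is a positive multiple of $\int T_{e^{-\pi Q_k}}(f_1,\dots,f_9)\,f_{10}$, where
$$
Q_k:=\sum_{j=1}^{10}|\xi_j|^2-\rho^T\Big(\sum_{j=1}^{10}C_j^TC_j\Big)^{-1}\rho,\qquad\rho:=\sum_{j=1}^{10}(C_j+iA_j)^T\xi_j,
$$
and $\xi_{10}=-\xi_1-\dots-\xi_9$. The integral in $t$ is bounded uniformly in $\vec\xi$, so $\operatorname{Re}Q_k\ge0$.

By \eqref{insep}, it suffices to show that \eqref{gauss} is a multiplier for $k\in\Rej$ and is not one for $k\in\Acc$.

\subsection{Boundedness when $k\in\Rej$}
We claim that, for some $\epsilon>0$ and all $F_j\ge0$,
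\begin{equation}\label{mixed}
\sum_{x\in\Z^a}\ \sum_{t\in\Z^{3a},\,|t|\le L}\ \prod_{j=1}^5F_j(x+A_jt,C_jt)\lesssim L^{a-\epsilon}\prod_{j=1}^5\|F_j(u,\eta)\|_{\ell^{r_j}_u(\ell^1_\eta)}.
\end{equation}
Suppose not. Localize in position and pass to level sets as in Section \ref{pfdichotomy}. Sort the positions also by the number of points above them. Along a sequence $L\to\infty$, we obtain moderate sets $E_j\subset W$, having $\nu_j\lesssim L^a$ positions and between $\mu_j$ and $2\mu_j$ points above each of them, such that
$$
\Gamma:=\{(y,y'):w_j\in E_j\text{ for }1\le j\le5\}\quad\text{satisfies}\quad|\Gamma|\ge L^{a-o(1)}\prod_j\mu_j\nu_j^{1/r_j}.
$$
Now $|\Gamma|\le|E_i||E_j|$ for $i\ne j$. The numbers $\alpha_j:=1/r_j+(1-1/r_j)/4$ lie in $(0,1)$ and add up to $2$, so $|\Gamma|\le\prod_j|E_j|^{\alpha_j}$. Hence
$$
L^{a-o(1)}\le\prod_j\mu_j^{\alpha_j-1}\nu_j^{\alpha_j-1/r_j}.
$$
The exponents of the $\mu_j$ are negative, while those of the $\nu_j$ are positive with sum $1$. So $\mu_j=L^{o(1)}$, $\nu_j=L^{a+o(1)}$ and $|\Gamma|\ge L^{2a-o(1)}$. Lemma \ref{rigid} gives a model, a contradiction. This proves \eqref{mixed}.

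By periodization and Parseval's identity,
$$
\sum_{\eta\in\Z^a}|Gf(u,\eta+\eta_0)|^2\lesssim\int|f(z)|^2e^{-\pi|z-u|^2}\,dz.
$$
So for $q\ge2$, the $\ell^q_u(\ell^2_\eta)$ norm of $Gf$ on any translate of $\Z^{2a}$ is $O(\|f\|_{L^q})$. If $f\in\EE_R$, then integration by parts and Bernstein's inequality give the same bound for $(|\eta|/R)^NGf(u,\eta)$, for each $N\in\N$.

Let all $f_j$ belong to $\EE_R$. Write $\Lambda$ as an average of sums over translates of the integer lattice, and apply \eqref{mixed} to $F_j=|Gf_j(u,\eta)\,Gf_{j+5}(u,-\eta)|$ on these translates. Where $|t|\sim2^iR$ we have $|C_jt|\gtrsim2^iR$ for some $j$, which gains a factor $2^{-iN}$. Summing over $i$ gives
$$
|\Lambda(f_1,\dots,f_{10})|\lesssim R^{a-\epsilon}\prod_{j=1}^{10}\|f_j\|_{L^{p_j}}.
$$
The restriction on $f_{10}$ can be dropped, since only its frequencies of size $O(R)$ matter. The symbol \eqref{gauss} is $e^{-\pi Q_k}$ times a dyadic sum of bumps at scale $R$ with coefficients $R^{-a}\log R$. By \eqref{series}, it is a multiplier.

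\subsection{Unboundedness when $k\in\Acc$}
Apply Lemma \ref{sets} with $\mathcal B=\{B_i,\,I-B_i:i=1,2,3\}$, so that every $w_j$ maps $P\times P$ into $P^*$. Dilate $P$ and $P^*$ by a large fixed integer. The positions of the points of $P^*$ are then distinct and well separated. For a nonzero $\varphi\ge0$ in $\EE_1$, put
$$
f(z):=\sum_{v\in P^*}\varphi(z-\Pi v)\,e^{2\pi i\langle\Theta v,z\rangle}.
$$
Then $f\in\EE_{CL}$ and $\|f\|_{L^q}\lesssim L^{a/q}$. Within a small fixed distance of $(\Pi v,\Theta v)$, the term indexed by $v$ dominates all the others, so $|Gf|\gtrsim1$ there.

Take $f_j:=f$ and $f_{j+5}:=\bar f$ for $j\le5$. The integrand of $\Lambda$ is then $\prod_{j=1}^5|Gf(\Pi w_j,\Theta w_j)|^2$. Hence
$$
\Lambda\gtrsim|P|^2\gtrsim L^{2a}\gtrsim L^a\prod_{j=1}^{10}\|f_j\|_{L^{p_j}}.
$$
On the relevant frequencies, $e^{-\pi Q_k}$ equals \eqref{gauss} times a dyadic sum of bumps at scales $2\le R\lesssim L$, with coefficients $R^a/\log R$. If \eqref{gauss} were a multiplier, then \eqref{series} would give $\Lambda\lesssim L^a(\log L)^{-1}\prod_j\|f_j\|_{L^{p_j}}$. This is impossible for large $L$. \qed

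\appendix

\section{Operators with at most four arguments}

Lemma \ref{rigid} uses five linear maps. The maps $y$, $y'$ and $y+y'$ produce the approximate group, and each of the other two makes it invariant under one matrix. Two noncommuting matrices are essential in Section \ref{pfencode}, so the proof does not reach $m\le4$. We do not know whether boundedness for rational symbols is decidable in those cases, or in low dimensions. The same question is left open for rational symbols when $p\ge1$, since the average $\mathcal A$ is then bounded by Minkowski's inequality.

\end{document}
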